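# Lyapunov-maximizing measures are generically periodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an open and dense set of $C^r$ linear cocycles over an expanding map have a unique Lyapunov-maximizing measure, supported on a periodic orbit. This holds in every dimension and for every $r\in(0,\infty]$, with no bunching, domination or irreducibility assumption. It follows that the Morse spectrum of a generic cocycle is the closed convex hull of corners produced by periodic orbits. The case of $1\times1$ cocycles proves the Yuan–Hunt conjecture for expanding maps in every $C^r$ topology.

## 1. Introduction

San Martin and Seco [SS] studied the Morse spectra of a cocycle. These are compact convex sets whose extreme points are vectors of Lyapunov exponents. They determined the symmetries of these sets and their position among the Weyl chambers. We ask which orbits produce the extreme points, and what the boundary looks like.

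### Setting and results

Let $M$ be a closed Riemannian manifold, normalized to have diameter at most $1$. Let $T$ be a $C^2$ map defined near a compact set $X\subset M$ with $TX=X$. Assume that $T|_X$ is open and transitive, and that $\|D_xT\,v\|>\|v\|$ for $x\in X$ and $v\neq0$.

Write $C^r(X)$ for the restrictions to $X$ of $C^r$ functions on $M$, where $r\in(0,\infty]$. The Lipschitz class is also allowed. The setting includes all $C^2$ expanding maps of closed connected manifolds. Through affine Cantor sets, it also includes every Hölder class on a transitive one-sided subshift of finite type (SFT).

For $A\in C^r(X,\mathrm{GL}_d(\mathbb R))$ put $A^n(x)=A(T^{n-1}x)\cdots A(x)$. Let $\lambda_1(A,\nu)\ge\dots\ge\lambda_d(A,\nu)$ be the integrated Lyapunov exponents of an invariant probability $\nu$. For $\chi\in\mathbb R^d$ set
$$\chi(A,\nu)=\sum_i\chi_i\lambda_i(A,\nu),\qquad \beta_\chi(A)=\sup_\nu\chi(A,\nu).$$
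A measure attaining the supremum is *$\chi$-maximizing*.

The cocycle is *$p$-dominated* if the singular value ratio $\sigma_{p+1}/\sigma_p$ of $A^n(x)$ decays exponentially, uniformly in $x$. Let $\mathcal D_\chi$ be the open set of $C^r$ cocycles that are $p$-dominated for every $p<d$ with $\chi_p<\chi_{p+1}$. If $\chi_1\ge\dots\ge\chi_d$, then $\mathcal D_\chi$ is the space of **all** $C^r$ cocycles. In particular, this is so for the top exponent, $\chi=(1,0,\dots,0)$.

**Theorem A.** *Let $r\in(0,\infty]$, $d\ge1$, and $\chi\in\mathbb Q^d$ with $\sum\chi_i\ne0$. On an open and dense subset of $\mathcal D_\chi$, the $\chi$-maximizing measure is unique, is supported on a periodic orbit, and is locally constant.*

Taking $d=1$ and $A=e^f$ gives the following.

**Corollary B.** *For every $r\in(0,\infty]$, an open and dense set of $f\in C^r(X)$ have a unique invariant probability maximizing $\int f\,d\nu$, and it is supported on a periodic orbit.*

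Let $\mathrm{Mo}(A)\subset\mathbb R^d$ be the Morse spectrum of the attractor component of the flag bundle over the natural extension of $T$. Let $\mathcal W_A$ be the group generated by the transpositions $(p,p+1)$ for which $A$ is not $p$-dominated. Then $\mathrm{Mo}(A)$ is the closed convex hull of the $\mathcal W_A$-orbits of the Lyapunov vectors of ergodic measures. The spectra of the other components are its images under permutations ([SS, §§3, 5, 8]; see also [Bo, §4]).

A *periodic corner* is a point of $\mathrm{Mo}(A)$ whose normal cone has nonempty interior and which is a permutation of the Lyapunov vector of a periodic orbit.

**Corollary C.** *For a residual set of $A\in C^r(X,\mathrm{GL}_d(\mathbb R))$, the normal cones at the periodic corners of $\mathrm{Mo}(A)$ have dense union in $\mathbb R^d$. In particular, $\mathrm{Mo}(A)$ is the closed convex hull of its periodic corners.*

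### Previous results

Yuan and Hunt [YH] conjectured that typical functions over expanding or Axiom A systems are maximized on periodic orbits.

- Contreras [Co] proved this for Lipschitz and Hölder functions over expanding maps.
- Huang, Lian, Ma, Xu and Zhang [HLMXZ] added Axiom A systems and the $C^1$ topology.
- For higher smoothness, Gao, Shen and Zhang [GSZ] treated expanding maps of the circle that are analytic or generic. They record the $C^r$ conjecture for $r\geq2$ as open, even on the circle.
- Hao, Koval and Li [HKL] recently proved prevalence of periodicity for Lipschitz functions on SFTs.

Bochi [Bo, §3] asked how complex the Lyapunov-maximizing measures of typical cocycles are. Bochi and Rams [BR] proved zero entropy for a class of dominated locally constant $2\times2$ cocycles. Bochi and Garibaldi [BGa] obtained extremal norms and superpolynomial periodic approximation under strong fiber bunching. Reduction theorems for almost additive sequences appear in [ZCZ].

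To my knowledge, Theorem A is new for every $d\ge2$, even among Hölder fiber-bunched cocycles. Corollary B is new for $r>1$ outside the cases of [GSZ]. We do not treat invertible base dynamics or perturbations constrained to $\mathrm{SL}_d$.

### The method

Contreras's method subtracts a small multiple of the distance to a periodic orbit. This perturbation is not smooth. The same obstacle arises for Hölder cocycles, because their invariant bundles can be much less regular than the permitted perturbations.

We use random perturbations instead. They force a maximizing measure to be *rigid*: all nearby periodic orbits have exactly its word frequencies. We show that rigidity implies linear word complexity (§4). If the support is infinite, this produces approximate identities involving a bounded number of periodic orbit segments (§6). A transversality estimate shows that these identities almost surely fail (§7).

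## 2. Standard tools

Until §8 assume $r<\infty$, and put $\alpha=\min(r,1)$. Constants $c>0$ and those in $O(\cdot)$ are independent of the word lengths and uniform on the neighbourhood of cocycles in use. For inverse branches, shadowing and Markov codings see [PU]. We will use the fact that the forward images of any nonempty open set cover $X$.

Put $\lambda^{(p)}=\lambda_1+\dots+\lambda_p$ and $c_p=\chi_p-\chi_{p+1}$, with $\chi_{d+1}=0$. Then $\chi(A,\nu)=\sum_pc_p\lambda^{(p)}(A,\nu)$. For a function $g$ write $g*A=e^{g/\sum\chi_i}A$, so that
$$\chi(g*A,\nu)=\chi(A,\nu)+\int g\,d\nu .$$
The invariant probability on a periodic orbit $O$ is denoted by $\nu_O$.

**Uniform upper bounds** [M2, Appendix A]. For a continuous cocycle $G$ over a compact system, $\frac1n\log\max_x\|G^n(x)\|$ converges to $\max_\nu\lambda_1(G,\nu)$.

**Domination.** By [BGo], $p$-domination over a compact invariant set is equivalent to a dominated splitting over its natural extension. It persists for nearby cocycles and on invariant sets in a small neighbourhood. The slow space $F_p^A(x)$ has codimension $p$ and depends only on $x$. Let $f_{A,p}(x)$ be the logarithm of the Euclidean Jacobian of
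$$A(x):\mathbb R^d/F^A_p(x)\to\mathbb R^d/F^A_p(Tx).$$
Put $f_{A,d}=\log|\det A|$. Then $\lambda^{(p)}(A,\nu)=\int f_{A,p}\,d\nu$.

Let $\vartheta_1<1$ exceed the rate of domination. For some $q$ and every complex cocycle $B$ uniformly close to $A$, the map $B^q(x)^{-1}$ sends a small neighbourhood of $F_p^A(T^qx)$ in the complex Grassmannian well inside the corresponding neighbourhood of $F^A_p(x)$. It contracts by $\vartheta_1^q$ there. Hence $F_p^B(x)$ and $f_{B,p}(x)$ extend holomorphically in $B$. Iterating the contraction gives
$$\operatorname{dist}(F^B_p(x),F^B_p(y))+|f_{B,p}(x)-f_{B,p}(y)|=O\Big(\vartheta_1^m+\sum_{i<m}\vartheta_1^i\|B(T^ix)-B(T^iy)\|\Big)\tag{2.1}$$
whenever the orbits of $x$ and $y$ stay close for $m$ steps.

**Continuity.** The function $\chi(A,\nu)$ is jointly upper semicontinuous for $A\in\mathcal D_\chi$. Kalinin [Ka, Theorem 1.4], applied to the natural extension, shows that the exponents of an ergodic measure are limits of those of periodic orbits. Hence $\beta_\chi$ is continuous on $\mathcal D_\chi$. The set of maximizing measures is nonempty and varies upper semicontinuously.

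For a residual set of $A$ this set is a single measure. Indeed, fix a smooth $g$ and $\epsilon>0$. The condition that $\int g\,d\nu$ varies by less than $\epsilon$ over maximizing measures is open. It is dense because the convex function $t\mapsto\beta_\chi((tg)*A)$ is differentiable almost everywhere. Now intersect over countably many $g$ and $\epsilon$.

**Mañé's lemma** (see [CLT], [Bo, §1]). Let $f$ be Hölder on an SFT, with maximal average $\beta$. The function
$$V(x)=\sup_{n\ge0}\max_{T^ny=x}\sum_{i<n}\big(f(T^iy)-\beta\big)$$
satisfies
$$f-\beta\le V\circ T-V,\quad\text{with equality on the support of every maximizing measure.}\tag{2.2}$$
If $f$ is Lipschitz for a metric contracted by inverse branches, then so is $V$, with norm bounded in terms of that of $f$.

**Rauzy graphs.** For a subshift $K$, let $\mathcal L_n(K)$ be its set of words of length $n$. The graph $\mathcal G_n(K)$ has vertices $\mathcal L_n(K)$ and edges $\mathcal L_{n+1}(K)$. Its closed walks correspond to periodic sequences whose $(n+1)$-words all occur in $K$. By Bressaud and Quas [BQ], it has a cycle of length $e^{o(n)}$.

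## 3. Reduction to a dominated subshift of small entropy

The first lemma replaces the extremal norms of [BGa] and needs no bunching.

**Lemma 3.1.** *Let $G$ be a Hölder cocycle over $X$ whose top exponent has a unique maximizing measure $\mu$. If $\beta=\lambda_1(G,\mu)$ is simple, then $\sup_{n,x}e^{-n\beta}\|G^n(x)\|<\infty$.*

*Proof.* Normalize $\beta=0$ and put $a_n=\max_{0\le m\le n}\max_x\|G^m(x)\|=e^{o(n)}$. It suffices to find $k$ and $c>0$ with $a_{2n+k}\ge ca_n^2$ for all $n$. Indeed, $ca_n>1$ would then force exponential growth.

Suppose instead that $a_{2n_j+j}<a_{n_j}^2/j$ for some sequence $n_j$. Choose $m_j\le n_j$, points $x_j$, unit vectors $e_j$ and unit covectors $l_j$ with $l_jG^{m_j}(x_j)e_j=a_{n_j}$. Since $a_{n_j}>j$, we have $m_j\to\infty$.

Let $\tau_j$ be the inverse branch of $T^{m_j}$ taking $T^{m_j}x_j$ to $x_j$, defined on a ball of fixed radius. Put
$$v_j(z)=G^{m_j}(\tau_jz)e_j/a_{n_j},\qquad \xi_j=l_jG^{m_j}(x_j)/a_{n_j}.$$
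The $v_j$ are uniformly Hölder. To see this, telescope the product: changing the factor $i$ steps from the end contributes $O(a_i\theta^i)$ to the Hölder constant, for some $\theta<1$.

Pass to a subsequence such that $x_j\to x$, $\xi_j\to\xi$, $T^{m_j}x_j\to z_0$, and $v_j\to v$ uniformly on an open ball $U\ni z_0$. Then $\|\xi\|=\|v(z_0)\|=1$. Define
$$W(y)=\operatorname{span}\{G^k(z)v(z):k\ge0,\ z\in U,\ T^kz=y\}.$$
The set where $\dim W$ is maximal is open and forward invariant, so it is all of $X$. Thus $W$ is a nonzero continuous invariant subbundle.

If $z\in U$ and $T^kz=x$, choose $z_j\to z$ with $T^kz_j=x_j$. Then
$$|\xi_jG^k(z_j)v_j(z_j)|\le a_{2n_j+k}/a_{n_j}^2\to0 .$$
So $\xi$ annihilates $W(x)$.

For each $k$, splitting off $k$ factors and taking limits gives $v(z_0)=G^k(y)w$ and $\xi=\xi'G^k(x)$, with $T^ky=z_0$ and $\|w\|,\|\xi'\|\le1$. By invariance, $w\in W(y)$ and $\xi'$ annihilates $W(T^kx)$. Thus the maximal norm of $G^k$ is at least $1$ both on $W$ and on the quotient by $W$.

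Each of these two cocycles therefore has a measure with top exponent $0$. Both measures must equal $\mu$, which contradicts simplicity. ∎

For sequences $x,y$, let $m(x,y)$ be the first index $i\ge0$ with $x_i\ne y_i$. Call $f$ *$\kappa$-regular* if $|f(x)-f(y)|=O(\kappa^{m(x,y)})$.

**Proposition 3.2.** *Let $\mathcal U\subset\mathcal D_\chi$ be open and nonempty. There are a nonempty open set $\mathcal U_0\subset\mathcal U$, a vector $\chi'$ with the same sum as $\chi$, an embedded SFT $Y_0\subset X$, and $\kappa<1$, such that the following hold for $B\in\mathcal U_0$. Here $c'_p=\chi'_p-\chi'_{p+1}$ and $I=\{p<d:c'_p\ne0\}$.*

1. *$\chi'(B,\nu)\le\chi(B,\nu)$ for all $\nu$, and $\beta_{\chi'}(B)=\beta_\chi(B)$.*
2. *All $\chi'$-maximizing measures of $B$ are supported in $Y_0$.*
3. *$B$ is $p$-dominated on $Y_0$ for $p\in I$, and $f_B:=\sum_pc'_pf_{B,p}$ is uniformly $\kappa$-regular.*
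4. *$\operatorname{dist}(x,y)^\alpha\le\kappa\operatorname{dist}(Tx,Ty)^\alpha$ when $x_0=y_0$, and $|\mathcal L_n(Y_0)|=O(\kappa^{-n/28})$.*

*Proof.* **Step 1: multiple exponents.** There is a nonmeagre set $\mathcal S\subset\mathcal U$ on which the $\chi$-maximizing measure $\mu_A$ is unique and the blocks of equal exponents of $\mu_A$ occupy the same indices. On each block $\chi$ is nonincreasing, since a dominated index cannot lie inside a block.

Let $\chi'$ be obtained by averaging $\chi$ over each block. Chebyshev's sum inequality gives $\chi'(B,\nu)\le\chi(B,\nu)$, with equality at $(A,\mu_A)$ for $A\in\mathcal S$. So $\mu_A$ is also the unique $\chi'$-maximizing measure. We have $c'_p=0$ inside blocks and $c'_p\ge c_p$ between blocks, so $\mathcal D_\chi\subset\mathcal D_{\chi'}$.

**Step 2: domination.** Rescale $\chi$ so that $\chi'$ is integral. Let $I^+=\{p\in I:c'_p>0\}$, and define
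$$G_B=\exp\Big(\sum_{p\notin I^+}c'_pf_{B,p}\Big)\bigotimes_{p\in I^+}(\wedge^pB)^{\otimes c'_p},$$
omitting terms with $c'_p=0$. This is a Hölder cocycle over $X$ with top exponent $\chi'(B,\nu)$. Lemma 3.1 applies to $G_A$ for $A\in\mathcal S$.

One constant $C_0$ therefore works on a nonmeagre subset of $\mathcal S$, which is dense in some open set. By continuity, (1) holds throughout that open set, and so does
$$\|G_B^n(x)\|\le C_0e^{n\beta},\qquad\beta=\beta_{\chi'}(B).$$

Let $K(B)$ be the union of the full orbits $(x^k)_{k\in\mathbb Z}$ on which $\|G_B^n(x^k)\|\ge C_0^{-1}e^{n\beta}$ for all $n,k$. It is compact, depends upper semicontinuously on $B$, and carries only maximizing measures.

It also carries every maximizing measure $\nu$. To see this, use the measurable norms $|v|_x=\sup_ne^{-n\beta}\|G_B^n(x)v\|$, which lie between $\|v\|$ and $C_0\|v\|$. The logarithm of the corresponding operator norm of $G_B^n$ is at most $n\beta$. By subadditivity its integral is at least $n\beta$. It therefore equals $n\beta$ almost everywhere.

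Take $A\in\mathcal S$ in our open set. Then $K(A)$ is uniquely ergodic. Uniformly on $K(A)$, for every $q$,
$$\log\|\wedge^qA^n\|\le n\lambda^{(q)}(A,\mu_A)+o(n).$$
The lower bound on $\|G_A^n\|$ forces equality up to $o(n)$ for $q\in I^+$. Since
$$\sigma_{p+1}/\sigma_p=\|\wedge^{p+1}\|\,\|\wedge^{p-1}\|/\|\wedge^p\|^2,$$
$A$ is $p$-dominated on $K(A)$ for $p\in I^+$, hence for all $p\in I$. Shrink the open set so that all $K(B)$ lie in a small neighbourhood of $K(A)$ where domination persists.

**Step 3: zero entropy.** We adapt Morris's argument [M1]. Lift to a Markov coding, and take an SFT that contains the lifts of all $K(B)$ and on which domination holds. Fix $B$. By (2.2) and [BQ], there are periodic orbits $O_n$ of period at most $n$ with
$$\chi'(B,\nu_{O_n})\ge\beta_{\chi'}(B)-O(n^{-\tau})\quad\text{for every }\tau.$$

Fix a large $t$. Take a smooth $\varphi_n\geq0$ that vanishes on $O_n$ and equals $1$ outside its $n^{-t}$-neighbourhood, with $\|\varphi_n\|_{C^r}=O(n^{t'})$ for some $t'$. The cocycles $(-n^{-t'-1}\varphi_n)*B$ converge to $B$. Comparison with $O_n$ shows that their maximizing measures give mass $1-o(1)$ to that neighbourhood.

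The neighbourhood is covered by $n$ Bowen balls of a fixed small radius and of length $m\ge ct\log n$. Cut a typical orbit of an ergodic maximizing measure into blocks of length $m$. For a suitable offset, all but a fraction $o(1)$ of the blocks start in the neighbourhood. Counting the possible sequences of blocks bounds the entropy by $\log(2n)/m+o(1)\le1/(ct)+o(1)$.

Thus, for every $h>0$, the cocycles whose maximizing measures all have entropy below $h$ are dense. They form an open set, since entropy is upper semicontinuous. By Baire's theorem and the variational principle, some $K(A_1)$ has zero topological entropy.

**Step 4: coding.** Bowen balls have exponentially small diameter. Hence $K(A_1)$ has box dimension zero and is totally disconnected. A fine clopen partition codes it as a subshift.

Let $Y_0$ be the SFT defined by its words of a large fixed length. Shadowing embeds $Y_0$ in $X$, and $Y_0$ contains every orbit staying close enough to $K(A_1)$. For a small neighbourhood $\mathcal U_0$ of $A_1$ we obtain (2), and (2.1) gives (3). As the defining length increases, $\kappa$ can be kept fixed while the entropy of $Y_0$ tends to zero. This gives (4). ∎

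Until §8, "maximizing" means $\chi'$-maximizing, or equivalently maximizing for $f_B$ on $Y_0$. The next lemma is a standard localization argument; compare [CLT].

**Lemma 3.3.** *Suppose a minimal set $K$ carries a maximizing measure of $A'\in\mathcal U_0$. Let $\varphi\ge0$ be small and smooth with zero set $K$, and put $A=(-\varphi)*A'$. For every neighbourhood of $K$, all maximizing measures of all $B$ sufficiently close to $A$ are supported in it.*

*Proof.* Let $B_j\to A$, and let $x^0$ be a limit of points in the supports of maximizing measures of $B_j$. Taking limits in (2.2) gives a solution $V'$ of (2.2) for $f_{A'}-\varphi$, and a full orbit $(x^k)$ along which equality holds.

Let $V$ solve (2.2) for $f_{A'}$, and put $U=V-V'$. Then $U(x^{k+1})-U(x^k)\ge\varphi(x^k)$. So $\sum_k\varphi(x^k)<\infty$, and $x^k$ approaches $K$ in both time directions. On $K$ the function $U$ is invariant, hence constant. It follows that $\sum_k\varphi(x^k)=0$, so $x^0\in K$. ∎

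Sections 4–7 prove the following statement.

**Proposition 3.4.** *Some cocycle in $\mathcal U_0$ has a periodic maximizing measure.*

## 4. Rigid measures

Distinct $n$-cylinders of $Y_0$ are at distance at least $e^{-O(n)}$. Their indicators therefore have smooth extensions $1_u$ with exponentially bounded $C^r$ norm. Fix $b$ and then an integer $C\ge2$ such that
$$e^{-b}\le\kappa,\qquad e^{-bn}\sum_{|u|=n}\|1_u\|_{C^r}=O(e^{-n}),\qquad\kappa^{C/4}e^b<1 .\tag{4.1}$$

**Definition.** An ergodic measure $\mu$ with support $K\subset Y_0$ is *rigid* if, for all large $n$, every word $u$ of length $n$ has frequency exactly $\mu[u]$ in every closed walk of $\mathcal G_{Cn}(K)$.

The next lemma is an isolation argument in the sense of [MVV]. Random cylinder perturbations are used in [BZ, DLZ], and a related equal-frequency principle appears in [HKL].

**Lemma 4.1.** *Let $f$ be $\kappa$-regular on $Y_0$. Let $g=\sum_{|u|\ge n_0}t_u1_u$, where the $t_u$ are independent and uniform on $[-e^{-b|u|},e^{-b|u|}]$. Almost surely, every ergodic maximizing measure of $f+g$ is rigid.*

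*Proof.* Put $W=|\mathcal L_{Cn}(Y_0)|$. Call a periodic orbit *competitive* if its period is at most $W$ and its $(f+g)$-average is within $\kappa^{Cn/2}$ of the maximum.

Fix a word $u$ of length $n$ and all variables except $t_u$. Among orbits of period at most $W$, the frequency of $u$ takes $O(W^2)$ values, spaced at least $W^{-2}$ apart. The best average among orbits with a given frequency is affine in $t_u$, with that frequency as its slope. So two given frequencies both occur among competitive orbits with probability $O(W^2\kappa^{Cn/2}e^{bn})$.

Summing over pairs of frequencies and over $u$ gives
$$O(W^7\kappa^{Cn/2}e^{bn})=O(\kappa^{Cn/4}e^{bn}),$$
which is summable. Almost surely, for all large $n$, all competitive orbits have the same $n$-word frequencies.

Let $\mu$ be an ergodic maximizing measure with support $K$. By (2.2), each simple cycle of $\mathcal G_{Cn}(K)$ has average within $O(\kappa^{Cn})$ of the maximum. It is therefore competitive for large $n$. Every closed walk decomposes into simple cycles, and so does the circulation on the edges defined by $\mu$. The lemma follows. ∎

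**Lemma 4.2.** *There is $E=E(C)$ with the following property. If $\mu$ is rigid with infinite support $K$, then $K$ is minimal and uniquely ergodic, and for all large $n$:*

1. *every closed walk of $\mathcal G_n(K)$ has length greater than $n/C$;*
2. *$\mu[u]\ge1/(En)$ for all $u\in\mathcal L_n(K)$, and so $|\mathcal L_n(K)|\le En$.*

*Proof.* Any invariant measure on $K$ defines circulations on the Rauzy graphs, so it equals $\mu$. As $\mu$ has full support, $K$ is minimal. A closed walk of $\mathcal G_n(K)$ contains every word of length $\lfloor n/C\rfloor$. Since $|\mathcal L_m(K)|\ge m+1$ for infinite $K$, this proves (1).

Let $H_j$ be the entropy of the distribution of words of length $C^j$, and put $h_j=H_j-H_{j-1}\ge0$. Concavity of block entropy gives $h_{j+1}\le Ch_j$.

Let $P_j$ be the greatest common divisor of the cycle lengths in the strongly connected graph $\mathcal G_{C^j}(K)$. Its vertices have a phase in $\mathbb Z/P_j$ that increases by one along edges. The phase is uniformly distributed under $\mu$, so $\log P_j\le H_j$. By rigidity, $P_j\mu[u]$ is a positive integer for every $u\in\mathcal L_{C^{j-1}}(K)$. Hence, for large $j$,
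$$\mu[u]\ge1/P_j,\qquad\max\{H_{j-1},(j-1)\log C\}\le\log P_j\le H_j .\tag{4.2}$$

Call $j$ *good* if two distinct words $w,w'$ of length $C^{j+2}$ in $K$ have the same prefix and the same suffix of length $C^j$.

Suppose $j$ is good. Close the two corresponding walks in $\mathcal G_{C^j}(K)$ by the same return path. Rigidity shows that $w$ and $w'$ contain each word of length $n=C^{j-1}$ equally often. If no word of length $n-1$ were repeated in $w$, reading from the left would force $w'=w$. So such a word is repeated, and $P_{j-2}\le C^{j+2}$.

By (4.2), $H_{j-3}\le(j+2)\log C$ and $h_{j-3}\le7\log C$. Using $h_{i+1}\le Ch_i$, we get
$$H_{j+2}+h_{j+1}\le j\log C+E_0,\qquad E_0=E_0(C).\tag{4.3}$$

Suppose $j$ is not good. A word of length $C^{j+2}$ is then determined by its prefix and suffix. The prefix determines the phase of the suffix. Thus
$$H_{j+2}\le2H_j-\log P_j\le H_j+h_j,$$
that is, $h_{j+1}+h_{j+2}\le h_j$. If none of $j+1,\dots,i$ is good, summing these inequalities gives
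$$H_{i+2}\le H_{j+2}+h_{j+1}.\tag{4.4}$$

Since $H_i\to\infty$, there are infinitely many good indices. For large $i$, apply (4.3) and (4.4) to the last good $j\le i$. This gives $\log P_i\le H_i\le i\log C+E_0$. Now (4.2) proves (2). ∎

The following consequence is in the spirit of Damanik and Lenz [DL].

**Lemma 4.3.** *For $K$ and $\mu$ as in Lemma 4.2 and any Hölder cocycle $G$, the functions $\frac1n\log\sigma_i(G^n(x))$ converge uniformly on $K$ to $\lambda_i(G,\mu)$.*

*Proof.* By taking exterior powers, it suffices to treat $\lambda=\lambda_1$. Unique ergodicity gives $\|G^n\|=O(e^{n(\lambda+\epsilon)})$ for each $\epsilon>0$.

Let $w=x[0,2n)$. The sets $T^{-i}[w]\cap K$, $0\le i<n/C$, are disjoint and have total measure at least $1/(2CE)$. By Kingman's theorem, for large $n$ independent of $x$, one of them contains a point $y$ with $\|G^{2n}(y)\|\ge e^{2n(\lambda-\epsilon)}$. The point $x'=T^iy\in[w]$ then satisfies $\|G^n(x')\|\ge ce^{n(\lambda-3\epsilon)}$.

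Telescoping gives $\|G^n(x)-G^n(x')\|=O(e^{n(\lambda+\epsilon)}\theta^n)$, with $\theta<1$ independent of $\epsilon$. For small $\epsilon$ this error is negligible. ∎

## 5. An adapted metric

**Assume from now on that Proposition 3.4 is false.** By Lemma 4.1, some $A'\in\mathcal U_0$ has a rigid maximizing measure $\mu_0$. Its support $K_0$ is infinite. Fix $A$ as in Lemma 3.3.

By Lemma 4.3 and [BGo], the Oseledets splittings of both $A$ and $DT$ extend to dominated splittings over the natural extension of $K_0$. Each summand has a uniform growth rate.

If $I\neq\emptyset$, put
$$\hat\lambda=\max_{p\in I}\big(\lambda_{p+1}(A,\mu_0)-\lambda_p(A,\mu_0)\big)<0 .$$
Increase $\kappa<1$ so that $\kappa\ge e^{\hat\lambda/2}$. The constants $b,C,E$ stay fixed, and Lemma 4.1 is always applied with the original $\kappa$. Fix $\Lambda$ larger than $1/\kappa$, $e^{-\hat\lambda}$ and $\operatorname{Lip}(T)^\alpha$.

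Let $0<\delta<|\hat\lambda|/4$. Its value will be chosen in §7 in terms of the constants already fixed. Put $\vartheta_1=e^{\hat\lambda+\delta}$. Choose $\vartheta\in(\vartheta_1,e^{\hat\lambda+2\delta})$ so that $-\alpha^{-1}\log\vartheta$ is not an exponent of $DT$ for $\mu_0$. Define the metric
$$D(x,y)=\max\{\operatorname{dist}(x,y)^\alpha,\ \vartheta^{m(x,y)}\}.$$
If $I=\emptyset$, as in Corollary B, take $D=\operatorname{dist}^\alpha$ and omit all statements involving $\hat\lambda$ or $\vartheta$.

From now on, $\operatorname{Lip}$ refers to $D$. We have
$$D(x,y)\le\kappa D(Tx,Ty)\ \text{ if }x_0=y_0,\qquad D(Tx,Ty)\le\Lambda D(x,y),\tag{5.1}$$
and hence $c\Lambda^{-m(x,y)}\le D(x,y)\le\kappa^{m(x,y)}$.

Let $Y\subset Y_0$ be the SFT defined by the words of $K_0$ of a sufficiently large length. Its entropy is less than $\delta$. By Lemma 3.3, it carries all maximizing measures of all cocycles in a small neighbourhood $\mathcal U_1\subset\mathcal U_0$ of $A$. We may also assume that the splitting of $A$ persists over $Y$ for all $B\in\mathcal U_1$, with uniform growth rates within $\delta/3$ of the original exponents.

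**Lemma 5.1.** *If $Y$ is close enough to $K_0$, then $\vartheta^iD(T^ix,T^iy)=O(D(x,y))$ for all $x,y\in Y$ and $i\ge0$.*

*Proof.* Only the term $\operatorname{dist}^\alpha$ needs an argument. Put $t=\vartheta^{1/\alpha}$. The cocycle $t\,DT$ is uniformly hyperbolic over the natural extension of $K_0$. So for some $q$ and all tangent vectors $v$ over $K_0$,
$$3t^q\|DT^qv\|\le\max\{\|v\|,\ t^{2q}\|DT^{2q}v\|\}.$$
Put $d_i=t^i\operatorname{dist}(T^ix,T^iy)$. By continuity, $2d_i\le\max(d_{i-q},d_{i+q})$ whenever $i\geq q$ and the points $T^{i-q}x,T^{i-q}y$ are sufficiently close. The maximum of $d_i$ is therefore attained at some $i<q$ or at some $i\ge m(x,y)-O(1)$. It is thus $O(\operatorname{dist}(x,y)+t^{m(x,y)})$. ∎

Combining this lemma with (2.1) and $\vartheta_1<\vartheta$ gives
$$\|f_B\|_\infty=O(1),\qquad\operatorname{Lip}f_B+\sum_{p\in I}\operatorname{Lip}F_p^B=O(1+\operatorname{Lip}B).\tag{5.2}$$
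This holds on $Y$ for all complex $B$ in a fixed neighbourhood of $A$ in the *uniform* norm. We take $\mathcal U_1$ well inside that neighbourhood.

## 6. Polygons

We regard periodic points as two-sided sequences, so that $T^{-1}$ is defined on them. Fix integers $k$ and $R\ge3$, and a number $\varepsilon>0$.

**Definition.** An *$N$-polygon* consists of an integer $\ell\ge\varepsilon N$ with $L:=R\ell\le N$, and periodic points $y_1,y_1',\dots,y_s,y_s'\in Y$ with $s\le k$ and periods at most $EN$, such that:

- **(P1)** All $2s$ points agree on $[0,L)$. Each pair $y_j,y'_j$ agrees on $[-L,L)$. The words $y_j[-2\ell,0)$ are distinct.
- **(P2)** In each of these sequences, two occurrences of a word of length $n\in[\ell,L]$ are more than $n/C$ apart.
- **(P3)** $\Delta:=D(y_1,y_1')=\max_jD(y_j,y_j')>0$.

Its functional is
$$\Phi(h)=\sum_{j=1}^s\sum_{i=1}^L\big[h(T^{-i}y_j)-h(T^{-i}y'_j)\big].$$
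By (5.1), $D(T^{-i}y_j,T^{-i}y_j')\le\kappa^i\Delta$ for $i\le L$. Hence
$$|\Phi(h)|=O(\Delta\operatorname{Lip}h).\tag{6.1}$$

**Proposition 6.1.** *There is $k=k(C,\kappa,\Lambda)$, and for each $R\ge3$ there is $\varepsilon=\varepsilon(C,\kappa,\Lambda,R)>0$, with the following property. Suppose a Lipschitz function $f$ on $Y$ has a rigid maximizing measure with infinite support $K$. Then for every large $N$ there is an $N$-polygon with*
$$|\Phi(f)|\le\kappa^{L/3}\Delta .$$

*Proof.* Put $a=\log(1/\kappa)/(3\log\Lambda)\le1/3$. For large $n$,
$$D(x,y)\le\kappa^{n/2}\ \Longrightarrow\ m(x,y)\ge an.\tag{6.2}$$

**Step 1: two periodic orbits.** The graph $\mathcal G_N(K)$ is strongly connected and is not a single cycle. Two of its simple cycles give distinct periodic orbits $O_1,O_2$. They have periods at most $EN$ and lie within $\kappa^N$ of $K$.

We apply the cutting procedure of [HLMXZ], with a small $\zeta>0$. Start with $O=O_1$ and $\rho=\kappa^N$. Suppose two distinct points $x,T^jx\in O$ are at distance less than $e^{\zeta N}\rho$. We may take $j\le|O|/2$. Replace $O$ by the orbit of the sequence that repeats $x[0,j)$. By (5.1), this orbit is within $e^{\zeta N}\rho/(1-\kappa)$ of the old one. Replace $\rho$ by $e^{2\zeta N}\rho$, so that $O$ remains within $\rho$ of $K$.

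While $\rho\le\kappa^{N/2}$, Lemma 4.2(1) and (6.2) give $|O|\ge aN/(2C)$. Each step at least halves the period. Put $s_0=\lceil\log_2(2CE/a)\rceil+1$, and choose $\zeta$ with $e^{2\zeta(s_0+1)}\le\kappa^{-1/2}$. The procedure then stops in fewer than $s_0$ steps.

At the end, distinct points of $O$ are at distance at least $\rho':=e^{\zeta N}\rho$, and $\rho'\le\kappa^{N/2}$. Choose $O'\in\{O_1,O_2\}$ different from $O$, and let $\Omega=O\cup O'$. All points of $\Omega$ are within $\rho$ of $K$.

**Step 2: a critical distance.** Call $U\subset\Omega$ *balanced* if $\nu_O(U)=\nu_{O'}(U)$. This property is preserved by $T^{\pm1}$. By rigidity and (6.2), all cylinders of length at most $n_1=\lfloor aN/(2C)\rfloor$ are balanced. Put
$$\rho_*=\max\{D(U,\Omega\setminus U):U\text{ is not balanced}\},$$
and fix $U$ attaining the maximum. An unbalanced set splits some $n_1$-cylinder, so $\rho_*\le\kappa^{n_1}$.

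Some point of $O'$ is at distance at least $\rho'/(3\Lambda)$ from $O$. Otherwise the nearest-point map $O'\to O$ would commute with $T$, and the two orbits would have the same itinerary. Consider the points of $\Omega$ reachable from this point by steps of size at most $\rho'/(3\Lambda|\Omega|)$. They form a set disjoint from $O$, which is therefore unbalanced. Hence
$$\rho_*\ge e^{\zeta N/2}\rho.\tag{6.3}$$

Define *clusters* as the classes of points of $\Omega$ joined by steps of size at most $\rho_*$. By maximality of $\rho_*$, every cluster is balanced. Its diameter is at most $|\Omega|\rho_*$. By (6.2), it lies in one cylinder of length $n_2=\lfloor an_1\rfloor$.

**Step 3: choosing $\ell$.** Choose a word $w$ of length $n_2$ such that $U\cap[w]$ is unbalanced. Put $n_3=\lfloor n_2/2\rfloor$. Let $\Gamma$ be the set of points of $\Omega$ that agree with $w$ on $[n_3,n_2)$. Lemma 4.2(1) and the bound on the periods give $|\Gamma|\le k$, with $k=k(C,\kappa,\Lambda)$.

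For distinct $x,y\in\Gamma$, let $\tau(x,y)\in\mathbb Z$ be the largest index below $n_3$ at which they differ. Among the numbers $\ell=(2R)^j\lceil\varepsilon N\rceil$, $0\le j\le k^2$, choose one such that no $|\tau(x,y)|$ lies in $[\ell,R\ell]$. Take $\varepsilon$ so small that all these choices satisfy
$$L=R\ell\le n_2/4,\qquad\kappa^L\ge e^{-\zeta N/2}.\tag{6.4}$$

Let $\Gamma'\subset\Gamma$ consist of the points of $\Omega$ that agree with $w$ on $[L,n_2)$. By the choice of $\ell$, they agree with $w$ on $[\ell,n_2)$. We partition $\Gamma'$ in two ways.

- Two points are in the same *past class* if they agree on $[-\ell,\ell)$. They then agree on $[-L,n_2)$. Each class is a shifted cylinder of length $n_2+\ell\le n_1$, so it is balanced.
- Two points are in the same *future class* if their images under $T^L$ lie in one cluster. Each class is the full preimage in $\Omega$ of a cluster, so it is balanced.

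**Step 4: a cycle of classes.** The set $\Omega\cap[w]$ is a union of past classes. So $P\cap U$ is unbalanced for some past class $P$.

Form a graph whose vertices are $P\cap U$, $P\setminus U$, and the other past classes. Join two vertices if they meet a common future class. The union of the vertices in any connected component is a union of future classes, so it is balanced. The component of $P\cap U$ must therefore contain $P\setminus U$.

A simple path between these two vertices gives pairs $x_j,x_j'$, $1\le j\le s\le k$, with these properties:

- each pair lies in one past class, and these classes are distinct;
- $x_1\in P\setminus U$ and $x'_1\in P\cap U$;
- $x'_j$ and $x_{j+1}$ lie in one future class, with indices taken cyclically.

Put $y_j=T^\ell x_j$ and $y'_j=T^\ell x'_j$. Then
$$\Delta:=\max_jD(y_j,y_j')\ge D(x_1,x_1')\ge\rho_*,$$
whereas
$$D(y'_j,y_{j+1})\le\kappa^{L-\ell}|\Omega|\rho_*\le\kappa^{L/2}\Delta.\tag{6.5}$$
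After cyclic relabelling we have an $N$-polygon. Property (P2) follows from Lemma 4.2(1).

**Step 5: the estimate.** By (2.2), $f-\beta=V\circ T-V+O(\rho)$ on $\Omega$, with $V$ Lipschitz. Therefore
$$\Phi(f)=\sum_j\big[V(y_{j+1})-V(y'_j)\big]-\sum_j\big[V(T^{-L}y_j)-V(T^{-L}y'_j)\big]+O(L\rho).$$
By (6.3) and (6.4), $\rho\le\kappa^L\Delta$. Together with (6.5), this gives $\Phi(f)=O(\kappa^{L/2}\Delta)$. ∎

## 7. Transversality

We now exclude these identities. The combination of small entropy with a transversality estimate has a precedent in [GSZ].

Choose an integer $J$, and then an integer $R\ge J$, such that
$$\kappa^{(J-2)/C}\le\Lambda^{-4},\qquad\kappa^{R/6}\Lambda^2e^{bJ}\le e^{-1}.\tag{7.1}$$
In particular $(J-2)/C\ge4$. Take $k$ and $\varepsilon$ from Proposition 6.1. None of these constants depends on $\delta$, so we may now require
$$5kE\delta<\varepsilon,\qquad12E\delta<\varepsilon\log\Lambda.\tag{7.2}$$
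The number of $N$-polygons in $Y$ is then $O(Ne^{2kE\delta N})=O(e^{\varepsilon N/2})$.

### Isolating one pair

For a polygon $\Pi$ put
$$n=J\ell,\qquad x=T^{-2\ell}y_1,\qquad x'=T^{-2\ell}y_1',\qquad u=x[0,n).$$
Then $D(x,x')\ge\Lambda^{-2\ell}\Delta$. We claim that, for Lipschitz $h$,
$$\Phi(1_uh)=h(x)-h(x')+O(\Lambda^{-4\ell}\Delta\operatorname{Lip}h).\tag{7.3}$$

For $1\le i\le L$, the points $T^{-i}y_j$ and $T^{-i}y'_j$ are either both in $[u]$ or both outside it. Suppose they are in $[u]$. By (P1), the word $y_j[0,n-2\ell)$ then also occurs in $y_j$ at position $2\ell-i$. If $i=2\ell$, (P1) forces $j=1$. Otherwise (P2) forces $i>(J-2)\ell/C$. Summing $\kappa^i\Delta\operatorname{Lip}h$ over the latter terms proves (7.3).

### The random perturbation

For each polygon choose $h_\Pi$ with
$$\|h_\Pi\|_{C^r}=O(1),\qquad h_\Pi(x)-h_\Pi(x')\ge\operatorname{dist}(x,x')^\alpha .$$
In the Hölder and Lipschitz classes, take $\operatorname{dist}(\cdot,x')^\alpha$. Otherwise take a multiple of a coordinate of a fixed Euclidean embedding of $M$. Write $g_\Pi=1_uh_\Pi$, and define
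$$B=\Big(\sum_{|v|\ge n_0}t_v1_v+\sum_\Pi t_\Pi g_\Pi\Big)*\Big(A+\sum_{|v|\ge n_0}1_vZ_v\Big).\tag{7.4}$$

Here $v$ runs over words of $Y_0$, and $\Pi$ runs over $N$-polygons with $N\ge n_0$. The number $t_v$ and the entries of the $d\times d$ matrix $Z_v$ are uniform on $[-e^{-b|v|},e^{-b|v|}]$. The number $t_\Pi$ is uniform on $[-e^{-bn},e^{-bn}]$, where $n=J\ell$. All these variables are independent.

By (4.1) and the count of polygons, the series converge in $C^r$. For large $n_0$, both $B$ and the second factor in (7.4) always lie in $\mathcal U_1$.

**Proposition 7.1.** *For every $N$-polygon with $N$ large,*
$$\mathbb P\big(|\Phi(f_B)|\le\kappa^{L/3}\Delta\big)=O(e^{-\ell}).$$

*Proof.* **Case 1: $D(x,x')=\operatorname{dist}(x,x')^\alpha$.** This is the only case when $I=\emptyset$. The quantity $\Phi(f_B)$ is affine in $t_\Pi$. By (7.3), its slope is at least $\frac12\Lambda^{-2\ell}\Delta$. The probability is thus $O(\kappa^{L/3}\Lambda^{2\ell}e^{bn})$, and (7.1) applies.

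**Case 2: $D(x,x')=\vartheta^m$, where $m=m(x,x')$.** Two distinct sequences with periods at most $EN$ differ within $2EN$ symbols. So $n\le L\le m\le2EN$. Put
$$i_0=m-n+1,\qquad v=x[i_0,m].$$
Thus $v$ has length $n$ and ends at the first disagreement of $x$ and $x'$.

Fix all random variables except $Z_u$ and $Z_v$. Let $B_0$ be the second factor in (7.4) with these matrices set to zero. For complex matrix functions $H$ on $Y$ define
$$\|H\|_*=\|H\|_\infty+\vartheta^n\operatorname{Lip}H,\qquad\Psi(H)=\vartheta^n\Delta^{-1}\Phi(f_{B_0+H}).$$
By (5.2) and (6.1), $\Psi$ is holomorphic and $O(1)$ on a $\|\cdot\|_*$-ball of fixed radius. By Cauchy's estimates, its second and third derivatives are $O(1)$ near $0$. Also $\|1_u\|_*,\|1_v\|_*\le2$, and
$$\vartheta^n\Delta^{-1}\Phi(f_B)=\Psi(1_uZ_u+1_vZ_v)+\text{constant}.\tag{7.5}$$
If $u=v$ there is only one summand. We will find a large second derivative of $\Psi$.

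*Step 1: a second variation.* Let $p\in I$ attain $\hat\lambda$, and let $p_-<p<p_+$ be its neighbours in $I\cup\{0,d\}$. Write $F_q=F_q^{B_0}$, with $F_0=\mathbb R^d$ and $F_d=0$. Consider the orthogonal complements
$$Q=F_{p_-}\ominus F_p,\qquad S=F_p\ominus F_{p_+}.$$
These bundles are uniformly Lipschitz by (5.2). On $Q\oplus S\cong F_{p_-}/F_{p_+}$, the cocycle $B_0$ acts as
$$\begin{pmatrix}\mathsf a&0\\\mathsf c&\mathsf e\end{pmatrix}.$$

Let $\gamma:Q\to S$ and $\omega:S\to Q$ be bundle maps, extended by zero on the orthogonal complements of their domains. Consider $B_{s,t}=B_0(\mathrm{Id}+s\gamma+t\omega)$.

The spaces $F_q$ with $q\ne p$ remain invariant. The function $f_{B_{s,t},q}$ is unchanged for $q\le p_-$. It changes by $\log\det(\mathrm{Id}-st\,\omega\gamma)$ for $q\ge p_+$.

Modulo $F_{p_+}$, the new $p$-th slow space is the kernel of $(\mathrm{Id},\eta)$ for some $\eta:S\to Q$. With $\eta'=\eta\circ T$, invariance reads
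$$\eta=\big(\mathsf a+\eta'(\mathsf c+s\mathsf e\gamma)\big)^{-1}\big(t\mathsf a\omega+\eta'(\mathsf e+t\mathsf c\omega)\big).$$
So $\eta=t\dot\eta+O(t^2)$, where $\dot\eta$ is independent of $s$ and satisfies
$$\dot\eta=\omega+\mathsf a^{-1}(\dot\eta\circ T)\mathsf e .\tag{7.6}$$
The function $f_{B_{s,t},p}$ changes by
$$\log\det\big(\mathrm{Id}+\mathsf a^{-1}\eta'(\mathsf c+s\mathsf e\gamma)\big)+O(t^2),$$
where the last term comes from the Euclidean normalization of volumes. Its mixed derivative is $\operatorname{tr}((\dot\eta-\omega)\gamma)$. Summing over all indices gives
$$\partial_s\partial_tf_{B_{s,t}}\big|_{s=t=0}=c'_p\operatorname{tr}(\dot\eta\gamma)-\chi'_p\operatorname{tr}(\omega\gamma).\tag{7.7}$$

*Step 2: choosing $\omega$ and $\gamma$.* Let $\mathcal R_i(z)$ be the operator $\xi\mapsto\mathsf a^i(z)^{-1}\xi\,\mathsf e^i(z)$, extended to all matrices by orthogonal projection. By (7.6),
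$$\dot\eta(z)=\sum_{i\ge0}\mathcal R_i(z)\,\omega(T^iz).$$
The growth bounds of §5 give
$$ce^{(\hat\lambda-\delta)i}\le\|\mathcal R_i(z)\|=O(\vartheta_1^i).$$
Telescoping and Lemma 5.1 give $\operatorname{Lip}\mathcal R_i=O((\vartheta_1/\vartheta)^i)$.

Take $\omega=1_v\omega_0$ and $\gamma=1_u\gamma_0$. Here $\omega_0$ and $\gamma_0$ are the orthogonal projections of constant matrices of norm one onto $\operatorname{Hom}(S,Q)$ and $\operatorname{Hom}(Q,S)$. They are uniformly Lipschitz, and the series gives
$$\|\dot\eta\|_\infty=O(1),\qquad\operatorname{Lip}\dot\eta=O(\vartheta^{-n}).$$

Split the series for $\dot\eta(x)-\dot\eta(x')$ into three parts.

- For $i<i_0$, the indicator $1_v$ takes the same value at $T^ix$ and $T^ix'$. These terms total $O(D(x,x'))=O(\vartheta^{i_0+n-1})$.
- For $i>i_0$, note that the first $n-1$ letters of $v$ occur at position $i_0$ in both sequences. By (P2), the terms vanish unless $i>i_0+(n-1)/C$. They total $O(\vartheta^{i_0+(n-1)/C})$.
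- For $i=i_0$, only $x$ contributes. Choose $\omega_0$ so that $\omega_0(T^{i_0}x)$ realizes the norm of $\mathcal R_{i_0}(x)$. By (7.2), this term has norm at least $c\vartheta^{i_0}e^{-3\delta i_0}\ge c\vartheta^{i_0}\Lambda^{-\ell/2}$.

By (7.1) and $\vartheta\le\kappa$, the first two parts are $O(\vartheta^{i_0}\Lambda^{-4\ell})$. So the third part dominates.

Choose $\gamma_0(x)$ proportional to the transpose of that term, and put $h=\operatorname{tr}(\dot\eta\gamma_0)$. Since $\gamma_0(x)-\gamma_0(x')=O(\vartheta^m)$, we obtain
$$|h(x)-h(x')|\ge c\vartheta^{i_0}\Lambda^{-\ell/2}\ge c\vartheta^{-n}\Lambda^{-5\ell/2}\Delta .$$
By (7.3), the same lower bound holds for $|\Phi(\operatorname{tr}(\dot\eta\gamma))|$, with a smaller $c$.

On the other hand, $\Phi(\operatorname{tr}(\omega\gamma))=O(\Delta)$, because $1_u1_v$ is constant on each pair of points appearing in $\Phi$. As $c'_p\ne0$, formula (7.7) yields
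$$|\Psi''(0)(B_0\gamma,B_0\omega)|\ge c\Lambda^{-5\ell/2}.\tag{7.8}$$

*Step 3: returning to the random variables.* Replace $B_0\gamma$ by $1_u$ times its value at $x$. Replace $B_0\omega$ by $1_v$ times its value at $T^{i_0}x$. Cylinders of length $n$ have diameter at most $\kappa^n$. So each error has uniform norm $O(\kappa^n)$ and Lipschitz constant $O(1+\kappa^n\vartheta^{-n})$. Its $\|\cdot\|_*$-norm is therefore $O(\kappa^n)=O(\Lambda^{-4\ell})$, and (7.8) persists.

The variables $(Z_u,Z_v)$ range over a cube of dimension at most $2d^2$ and side $2e^{-bn}$. On this cube $\Psi''$ varies by $O(e^{-bn})=O(\Lambda^{-4\ell})$. By polarization, there is a unit direction in which the second derivative of (7.5) has absolute value at least $\Lambda^{-3\ell}$ throughout the cube.

On each line in this direction, the set where (7.5) has absolute value at most $\kappa^{L/3}$ has length $O(\kappa^{L/6}\Lambda^{3\ell/2})$. Fubini's theorem bounds the probability by $O(\kappa^{L/6}\Lambda^{3\ell/2}e^{bn})$. This is $O(e^{-\ell})$ by (7.1). ∎

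**Proof of Proposition 3.4.** There are $O(e^{\varepsilon N/2})$ $N$-polygons, and each has $\ell\ge\varepsilon N$. By Proposition 7.1 and Borel–Cantelli, almost surely every $N$-polygon with $N$ large satisfies $|\Phi(f_B)|>\kappa^{L/3}\Delta$.

Apply Lemma 4.1 conditionally on the variables $Z_v$ and $t_\Pi$. Almost surely, every ergodic maximizing measure of $B$ is rigid. Such a measure is supported in $Y$, and by our standing assumption its support is infinite. This contradicts Proposition 6.1. ∎

## 8. Proofs of the main results

**Proof of Theorem A.** Let $r<\infty$, and let $\mathcal U\subset\mathcal D_\chi$ be open and nonempty. By Propositions 3.2 and 3.4, some cocycle in $\mathcal U_0$ has a periodic $\chi'$-maximizing measure $\nu_O$. A small neighbourhood of $O$ carries no other invariant probability. So Lemma 3.3 gives a nonempty open set $\mathcal V\subset\mathcal U_0$ on which $\nu_O$ is $\chi'$-maximizing. By Proposition 3.2(1), it is also $\chi$-maximizing there.

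Let $\nu$ be any $\chi$-maximizing measure of $B\in\mathcal V$. Take a smooth $\varphi\ge0$ with zero set $O$, so small that $\varphi*B\in\mathcal V$. Then
$$\chi(B,\nu)+\int\varphi\,d\nu\le\chi(B,\nu_O)=\chi(B,\nu).$$
Hence $\nu=\nu_O$. The union of all such sets $\mathcal V$ is open and dense.

For $r=\infty$, use the result for every integer $r$ and the density of smooth cocycles in $C^r$. ∎

**Proof of Corollary C.** Consider the cocycles $A$ with the following two properties.

- For each rational $\chi$ with nonzero sum, $A$ lies either in the open set of Theorem A or outside the closure of $\mathcal D_\chi$.
- The return matrix at each periodic point has distinct complex eigenvalues.

These cocycles form a residual set. Fix one of them.

Take a rational $\chi$ with distinct entries and nonzero sum. After applying an element of $\mathcal W_A$, we have $c_p>0$ at each nondominated index $p<d$. Then $A\in\mathcal D_\chi$. By the rearrangement inequality, the support function of $\mathrm{Mo}(A)$ at $\tilde\chi$ equals $\beta_{\tilde\chi}(A)$ for all $\tilde\chi$ near $\chi$.

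Let $O$ be the orbit given by Theorem A. It suffices to show that $\nu_O$ is $\tilde\chi$-maximizing for all $\tilde\chi$ near $\chi$.

Let $\theta\le1$ be a common Hölder exponent of $A$ and of the functions $f_{A,p}$ at dominated indices. For an invariant probability $\nu$ put
$$g=\operatorname{dist}(\cdot,O)^\theta,\qquad t=\int g\,d\nu,\qquad u_p=\lambda^{(p)}(A,\nu)-\lambda^{(p)}(A,\nu_O),\qquad w=-\sum_pc_pu_p\ge0 .$$

For a small $\varphi$ as in the previous proof, $\nu_O$ is maximizing for $\varphi*A$. Hence $\int\varphi\,d\nu\le w$. Expansion near $O$ gives $g\circ T\ge(1+c)g-O(\varphi)$ on $X$. Integrating, we get $t=O(w)$.

At dominated indices and at $p=d$, we have $|u_p|=O(t)$. For any other $p$, the return matrix is diagonalizable over $\mathbb C$. So there are Euclidean norms along $O$ for which $\log\|\wedge^pA\|\le\lambda^{(p)}(A,\nu_O)$ on $O$. Extending these norms smoothly and integrating gives $u_p\le O(t)$.

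Since $c_p>0$ at these indices and $\sum_pc_pu_p=-w$, it follows that $|u_p|=O(w)$ for every $p$, uniformly in $\nu$. Hence $\sum_p\tilde c_pu_p\le0$ for all $\nu$ whenever $\tilde c$ is close to $c$. This proves that $\chi$ lies in the interior of the normal cone at a periodic corner.

Such directions, with their $\mathcal W_A$-images, are dense in $\mathbb R^d$. Finally, a compact convex set is determined by its support function on a dense set of directions. ∎
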